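\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\def\B{\mathrm{B}}
\def\set{\mathcal S}
\def\law{\mathcal L}
\def\M{\mathcal M}
\def\h{\mathrm h}
\def\1{\mathbf 1}
\def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On continuity of the phase transition and chemical distances in correlated percolation without positive association}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study site percolation on $\Z^d$, $d\ge2$, in a stationary random environment which satisfies a logarithmic Sobolev inequality. We prove that the density of the infinite cluster is a continuous function of the law of the environment. In particular, there is no percolation at criticality. We also prove that local uniqueness, linear bounds on chemical distances and a shape theorem hold whenever an infinite cluster exists.

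We assume no FKG inequality, no symmetry other than translations, and no rate of decay of correlations. The results apply to the level sets of every stationary Gaussian field with spectral density bounded away from zero and infinity, including fields with non-summable covariance. The proof rests on the entropy cost of making clusters small and on a H\"older inequality for disjoint clusters.
\end{abstract}

\bigskip

Drewitz, R\'ath and Sapozhnikov \cite{DRS} gave five conditions on a family of correlated percolation models under which the graph distance on the infinite cluster is asymptotically a norm. Two of the conditions concern the infinite cluster itself: {\bf S1} is a quantitative form of local uniqueness, and {\bf S2} is the continuity of the density. This leaves two questions. Does {\bf S1} follow from the mere existence of an infinite cluster? Does the density remain continuous at the critical point?

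For Bernoulli percolation the first question is answered by the theorem of Grimmett and Marstrand \cite{GM}, see also \cite{AP,DERST}. For the Gaussian free field and the vacant set of random interlacements it was answered in \cite{DGRS} and \cite{DGRST}, by arguments designed for these models. The second question was open until 2026 even for Bernoulli percolation on $\Z^3$. Kozma and Nitzan \cite{KN} reduced it to a correlation inequality, which was then proved \cite{Leder,OAI}, and Wu and Yang \cite{WY} found a short direct argument. There are extensions to independent long-range bonds \cite{Pei} and to the random-cluster model with $1<q<2$ \cite{FK}, and there is a criterion for positively associated planar models \cite{Bal}. All these models satisfy the FKG inequality.

In this paper we answer both questions for a class of dependent models defined by a single functional inequality. The class contains models with infinite range of dependence and with non-summable correlations of both signs. We know of no earlier general theorem on either question which allows this in dimensions $d\ge3$.

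The class does not contain the level sets of the massless free field or the vacant set of random interlacements, and we do not settle continuity at the critical point for these two models. Remark~\ref{rem:gff} explains where the argument stops.

\section{Model and results}\label{sec:results}

Fix $d\ge2$ and $A\ge1$. An \emph{environment} is a real random field $\psi=(\psi_x)_{x\in\Z^d}$ with the following properties.
\begin{itemize}
\item[{\bf E1}] The law of $\psi$ is invariant under the translations of $\Z^d$.
\item[{\bf E2}] For every bounded $C^1$ function $f$ of finitely many coordinates with bounded gradient,
\[
\E[f^2\log f^2]-\E[f^2]\log\E[f^2]\le 2A\,\E\big[|\nabla f|_2^2\big],\qquad f=f(\psi).
\]
\end{itemize}
Let $\mathcal E_A$ be the set of laws of environments, with the topology of weak convergence of finite-dimensional distributions. Both conditions pass to limits.

Let $(\xi_x)_{x\in\Z^d}$ be independent standard Gaussian variables, independent of $\psi$, and put
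\[
\omega_x=\1\{\xi_x+\psi_x\ge0\},\qquad \set=\{x\in\Z^d:\omega_x=1\}.
\]
The sites of $\set$ are \emph{open}, and its nearest neighbor components are \emph{clusters}. Given $\psi$, the sites are open independently with probabilities $\Phi(\psi_x)$, where $\Phi$ is the Gaussian distribution function. We write $\P^\psi$ for this product measure and $\P$ for its average over $\psi$. Let $\set_\infty$ be the union of the infinite clusters, and let
\[
\theta=\theta(\psi)=\P[0\in\set_\infty],
\]
a function of the law of $\psi$. We denote the $\ell^\infty$-balls of $\Z^d$ by $\B(x,t)$, and $\B(t)=\B(0,t)$.

\begin{theorem}[Continuity]\label{thm:cont}
The function $\theta$ is continuous on $\mathcal E_A$. In particular, for every environment $\psi$ the critical level $h_*=\sup\{h:\theta(\psi-h)>0\}$ is finite, and almost surely $\{x:\xi_x+\psi_x\ge h_*\}$ has no infinite cluster.
\end{theorem}

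\begin{theorem}[Local uniqueness and chemical distance]\label{thm:chem}
Every law in $\mathcal E_A$ with $\theta>0$ has a neighborhood in $\mathcal E_A$ on which the following holds, with constants $c>0$ and $C<\infty$ that are uniform over the neighborhood. For all $t\ge1$, with probability at least $1-C\exp(-ct^{1/(4d)})$,
\begin{itemize}\itemsep0pt
\item[(a)] $\set_\infty$ meets $\B(t)$, and
\item[(b)] any two sites of $\B(t)$ whose clusters have $\ell^\infty$-diameter at least $\sqrt t$ are joined by an open path in $\B(2t)$ of length at most $Ct$.
\end{itemize}
\end{theorem}

Thus the conditions {\bf S1} and {\bf S2} of \cite{DRS} hold wherever $\theta>0$. Let $\B_\set(0,t)$ be the set of sites joined to $0$ by an open path of length at most $t$.

\begin{theorem}[Shape theorem]\label{thm:shape}
If $\theta(\psi)>0$, then there is a norm on $\R^d$, with unit ball $\mathcal D$, such that almost surely on $\{0\in\set_\infty\}$, for every $\eps\in(0,1)$ and all large $t$,
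\[
\set_\infty\cap(1-\eps)t\mathcal D\subseteq\B_\set(0,t)\subseteq\set_\infty\cap(1+\eps)t\mathcal D.
\]
\end{theorem}

\begin{remark}\label{rem:gff}
For a Gaussian field, {\bf E2} says that the covariance operator is bounded on $\ell^2(\Z^d)$. For the massless free field it fails, because shifting the field by a constant costs no entropy per unit volume. Our proof needs the constants in Lemma~\ref{l:lsi} to be independent of the volume.
\end{remark}

Here is the idea of the proof. Assume $\theta>0$. Let $\sigma(n)$ be the least relative entropy per site, with respect to $\P$, of a stationary law under which half of the space sees only clusters of size at most $n$. Closing a grid gives $\sigma(n)\le Cn^{-1/d}$. A H\"older inequality for disjoint clusters gives $\sigma(n)\gg1/n$.

The main step improves this to $\sigma(n)\ge cn^{-2/3}$. If we overlay $k$ independent stationary partitions into cells of size $n$, then the cells shrink to size about $n/k^d$. If the cost were only multiplied by $k$, we would get $\sigma(n/k^d)\le k\sigma(n)$, which is a gain because $d\ge2$. Intersecting independent configurations is far too expensive, since it changes the density of open sites. We therefore couple the configurations so that their partitions are independent on a sparse random set $\Gamma$, while their intersection carries little information about $\Gamma$. What holds at most points of $\Gamma$ then holds at most sites.

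The same argument shows that, at suitable scales, all cheap partitions are nearly invariant under a common random translation. From this we deduce that under $\P$ a box contains a dominant cluster with very high probability. This is a statement about finitely many sites, so it survives small changes of the environment, and the theorems follow by renormalization. Relative entropy was used in critical percolation, in a different way, in \cite{DM}.

\medskip

Section~\ref{sec:appl} contains examples. Section~\ref{sec:entropy} collects the entropy inequalities. In Section~\ref{sec:regular} we state the H\"older inequality and obtain the first bounds on $\sigma$. The coupling is built in Section~\ref{sec:super} and applied in Section~\ref{sec:cost}. Section~\ref{sec:giant} produces the dominant cluster. The main theorems are proved in Section~\ref{sec:proofs}, and the H\"older inequality in Section~\ref{sec:holder}. The constants $c,C$ may vary between occurrences.

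\section{Applications}\label{sec:appl}

We use three standard facts \cite{Led}. A Gaussian vector whose covariance matrix has norm at most $A$ satisfies {\bf E2}. So does a vector with density $e^{-U}$ and $\nabla^2U\ge1/A$. A smooth $\ell^2$-Lipschitz map preserves {\bf E2}, up to the value of $A$.

\subsection{Bernoulli percolation}

A constant field $\psi$ gives Bernoulli site percolation. In this case our argument is another proof that $\theta(p_c)=0$. It uses neither the inequality of \cite{KN} nor a quantitative two-arm estimate.

\subsection{Level sets of Gaussian fields}

\begin{corollary}\label{cor:gauss}
Let $\varphi$ be a centered stationary Gaussian field on $\Z^d$, $d\ge2$, with a spectral density $f$ such that $0<a\le f\le b<\infty$. The density of the infinite cluster of $\{\varphi\ge h\}$ is continuous in $h\in\R$ and vanishes at the critical level $h_*$. The conclusions of Theorems~\ref{thm:chem} and \ref{thm:shape} hold for every $h<h_*$.
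\end{corollary}

\begin{proof}
We have $\varphi/\sqrt a=\xi+\psi$ in law, where $\psi$ is Gaussian with spectral density $f/a-1$. It satisfies {\bf E2} with $A=b/a$.
\end{proof}

For example, for $f(k)=1+\1\{|k|_2\le1\}$ the covariance oscillates with amplitude of order $|x|^{-(d+1)/2}$. It is not absolutely summable in any dimension.

\subsection{The gradient of the free field}

The gradient of the massless free field $\varphi$ on $\Z^d$, $d\ge2$, is a stationary Gaussian field whose covariance operator is a multiple of an orthogonal projection. Hence our theorems apply to
$\psi_x=F\big((\varphi_{x+e}-\varphi_x)_{|e|_1=1}\big)$ for every smooth Lipschitz function $F$, monotone or not.

\subsection{Ising models with couplings of both signs}

Consider spins $\tau_x=\pm1$ with formal weight $\exp\big(\frac12\sum_{x,y}J(x-y)\tau_x\tau_y+h\sum_x\tau_x\big)$, where $J$ is even and $\sum_x|J(x)|<1/2$. By Dobrushin's criterion the Gibbs measure is unique, and hence continuous in $h$. Following \cite{BB}, work on a torus, let $M=J+\frac12\mathrm{Id}$, and let $\chi=M\tau+M^{1/2}\zeta$ with $\zeta$ standard Gaussian. The density of $\chi$ is proportional to
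$\exp\big(-\frac12\langle\chi,M^{-1}\chi\rangle+\sum_x\log\cosh(\chi_x+h)\big)$, which is uniformly log-concave. Given $\chi$, the spins are independent, and $\tau_x=1$ with probability $\Phi(\psi_x)$, where
\[
\psi_x=\Phi^{-1}\big((1+e^{-2(\chi_x+h)})^{-1}\big)
\]
is a smooth Lipschitz function of $\chi_x$. These fields are tight for bounded $h$, and their infinite volume limits belong to one class $\mathcal E_A$. So the density of the infinite $+$ cluster is continuous in $h$, and Theorems~\ref{thm:chem} and \ref{thm:shape} apply when it is positive.

\section{Relative entropy}\label{sec:entropy}

We write $D(\cdot\|\cdot)$ for relative entropy, $H$ for Shannon entropy, $I$ for mutual information, $\h$ for the binary entropy function and $\law$ for the law of a random variable. A subscript denotes restriction to a set of sites, and is omitted when the set is clear. For a random configuration $\omega'$ on a finite set, and a reference measure $\pi^W$ depending on $W$,
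\begin{equation}\label{eq:chain}
\E D\big(\law(\omega'|W,W')\,\|\,\pi^W\big)=\E D\big(\law(\omega'|W)\,\|\,\pi^W\big)+I(\omega';W'|W).
\end{equation}
We abbreviate $D(\omega')=D(\law(\omega')\|\P)$ and $D(\omega'|W)=\E D(\law(\omega'|W)\|\P)$.

We need two classical consequences of {\bf E2}. By the Otto--Villani theorem \cite{OV,BGL}, for finite $\Lambda$ every random vector $\tilde\psi\in\R^\Lambda$ can be coupled with $\psi_\Lambda$ so that
\begin{equation}\label{eq:T2}
\E|\tilde\psi-\psi_\Lambda|_2^2\le2A\,D\big(\law(\tilde\psi)\|\law(\psi_\Lambda)\big).
\end{equation}
(If $\psi_\Lambda$ has no density, add a small Gaussian noise to both vectors and let it tend to zero.) By Herbst's bound \cite{Led}, every $1$-Lipschitz function $f$ of $\psi_\Lambda$ satisfies
\begin{equation}\label{eq:herbst}
\P[f\ge\E f+u]\le e^{-u^2/(2A)},\qquad u\ge0.
\end{equation}

Let $\tilde\omega$ have a law $\nu$ on $\{0,1\}^\Lambda$. A \emph{posterior environment} for $\tilde\omega$ is a vector $\tilde\psi$ which, given $\tilde\omega$ and all other variables in play, has the law of $\psi_\Lambda$ conditioned on $\omega_\Lambda=\tilde\omega$. Put
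\begin{equation}\label{eq:D12}
D_1=D\big(\law(\tilde\psi)\|\law(\psi_\Lambda)\big),\qquad D_2=\E D\big(\law(\tilde\omega|\tilde\psi)\|\P^{\tilde\psi}\big).
\end{equation}

\begin{lemma}\label{l:lsi}
(a) $D(\nu\|\P)=D_1+D_2\le2AD_2$.

(b) There are laws $\nu^\psi$ on $\{0,1\}^\Lambda$ with $\E\nu^\psi=\nu$ and $\E D(\nu^\psi\|\P^\psi)\le2A\,D(\nu\|\P)$.
\end{lemma}

Part (a) is an entropy contraction familiar from the analysis of sampling algorithms \cite{CCSW}.

\begin{proof}
Tilt the law of $(\psi_\Lambda,\xi_\Lambda)$ by $f=\frac{d\nu}{d\P}(\omega_\Lambda)$, and call the result $(\tilde\psi,\tilde\xi)$. This realizes the pair $(\tilde\psi,\tilde\omega)$, and the chain rule gives the equality in (a). Since $f$ depends only on $\omega$, we also have $D_2=\E D(\law(\tilde\xi|\tilde\psi)\|\gamma)$, where $\gamma$ is the standard Gaussian measure. A law with mean $m$ has entropy at least $|m|_2^2/2$ relative to $\gamma$. So $m=\E[\tilde\xi|\tilde\psi]$ satisfies $\E|m|_2^2\le2D_2$.

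The density of $\tilde\psi$ is $F(\psi)=\int f\,d\P^\psi$, and differentiating the Gaussian kernel gives $\nabla\log F=m$. Apply {\bf E2} to $\sqrt{F+\eps}$ and let $\eps\to0$. This yields $D_1\le\frac A2\E|m|_2^2\le AD_2$, which proves (a).

For (b), couple $\psi_\Lambda$ with $\tilde\psi$ as in \eqref{eq:T2}, independently of $\tilde\xi$ given $\tilde\psi$. Let $v=\tilde\psi-\psi_\Lambda$. Then $\tilde\omega$ is the configuration defined by the environment $\psi$ and the noise $\tilde\xi+v$, and
\[
\E D\big(\law(\tilde\xi+v|\psi,\tilde\psi)\|\gamma\big)=D_2+\E\langle v,m\rangle+\tfrac12\E|v|_2^2\le2D_2+\E|v|_2^2\le2D_2+2AD_1.
\]
By convexity and data processing, $\nu^\psi=\law(\tilde\omega|\psi)$ has the required property.
\end{proof}

The next lemma replaces the FKG inequality. For product measures it is an entropic form of Harris' inequality, in the spirit of \cite{GRST}.

\begin{lemma}\label{l:min}
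Let $\nu_0,\dots,\nu_k$ be laws on $\{0,1\}^\Lambda$. For any product measure $\pi$ they have a coupling $(\omega^0,\dots,\omega^k)$ such that $\omega'=\min_i\omega^i$ satisfies $D(\law(\omega')\|\pi)\le\sum_iD(\nu_i\|\pi)$. They also have a coupling such that $D(\omega')\le2A\sum_iD(\nu_i\|\P)$.
\end{lemma}

\begin{proof}
Visit the sites in a fixed order. Let $p_x^i$ be the $\nu_i$-probability that $x$ is open, given the earlier values of $\omega^i$. Put $\omega_x^i=\1\{U_x\le p_x^i\}$, with $U_x$ independent and uniform on $[0,1]$. Given the past of all the configurations, $\omega'_x$ is Bernoulli with parameter $\min_ip_x^i$. Its entropy relative to $\pi_x$ is one of the terms of $\sum_iD(\mathrm{Ber}(p^i_x)\|\pi_x)$. The chain rule and convexity give the first claim. For the second, apply the first to $\pi=\P^\psi$ and the laws $\nu_i^\psi$ of Lemma~\ref{l:lsi}(b), and average over $\psi$.
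\end{proof}

\begin{lemma}\label{l:shearer}
If each site of $\Lambda$ lies in at most $M$ of the sets $T_i\subseteq\Lambda$, then for every law $\nu$ on $\{0,1\}^\Lambda$,
\[
\sum_iD(\nu_{T_i}\|\P_{T_i})\le2AM\,D(\nu\|\P).
\]
In particular, if $E_i$ depends on the sites of $T_i$, then $\P[\bigcap_iE_i]\le\prod_i\P[E_i]^{1/(2AM)}$.
\end{lemma}

\begin{proof}
For a product reference measure the first bound holds with the constant $M$. This is Shearer's inequality: by convexity, the term of a site in the chain rule on $T_i$ is at most its term in the chain rule on $\Lambda$. Apply this to $\nu^\psi$ and $\P^\psi$, and average. For the second bound take $\nu=\P[\,\cdot\,|\bigcap_iE_i]$.
\end{proof}

It follows that $\P$ is ergodic under every non-zero translation. Indeed, let $E$ be invariant under such a translation, with $\P[E]>0$, and let $\nu=\P[\,\cdot\,|E]$. Then $D(\nu_\Lambda\|\P_\Lambda)\le-\log\P[E]$ for all $\Lambda$. Lemma~\ref{l:shearer}, applied to many disjoint translates of a finite set $T$, gives $\nu_T=\P_T$. So $\P[E]=1$. The law $\P$ also has finite energy, so by \cite{BK} there is almost surely at most one infinite cluster.

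\begin{definition}
For $s\ge0$, let $\M(s)$ be the set of stationary laws $\nu$ on $\{0,1\}^{\Z^d}$ such that $D(\nu_T\|\P_T)\le s|T|$ for all finite $T$. This set is convex and weakly compact.
\end{definition}

From now on $\Lambda=[0,N)^d\cap\Z^d$ and $V=N^d$. Configurations on $\Lambda$ are extended by closed sites, and $o(V)$ refers to $N\to\infty$ with all other parameters fixed. Given a random configuration $\omega'$ on $\Lambda$ for infinitely many $N$, recenter it at an independent uniform site of $\Lambda$. We call any limit point of the resulting laws a \emph{local limit} of $\omega'$. It is stationary. Lemma~\ref{l:shearer}, applied to the translates of $T$ inside $\Lambda$, and convexity show that
\begin{equation}\label{eq:limit}
\text{if $D(\omega')\le sV$, then every local limit of $\omega'$ belongs to $\M(2As)$.}
\end{equation}

\section{Regular sites and small clusters}\label{sec:regular}

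In Sections~\ref{sec:regular}--\ref{sec:giant} we fix an environment with $\theta>0$. Let $\delta>0$ be small. We write $\delta'$ for positive quantities which depend only on $\delta,A,d$ and tend to $0$ with $\delta$. They may change from line to line.

\begin{definition}
Let $r<R$ be integers. A site $x$ is \emph{regular} if exactly one component of $\set\cap\B(x,R)$ meets both $\B(x,r)$ and $\B(x,R)\setminus\B(x,R-1)$, and this \emph{crossing component} contains at least $\frac\theta2|\B(r)|$ sites of $\B(x,r)$. In this case $C_x$ denotes the cluster containing the crossing component. We write $x\sim y$ if $x=y$, or if both are regular and $C_x=C_y$. The equivalence classes of $\sim$ are called \emph{classes}. A site $x$ is \emph{$n$-small} if every cluster meeting $\B(x,r)$ has at most $n$ sites.
\end{definition}

By the ergodic theorem we can choose $r$ such that $|\set_\infty\cap\B(r-1)|\ge\frac\theta2|\B(r)|$ with probability at least $1-\delta$. In particular,
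\begin{equation}\label{eq:delta}
\P[0\text{ is $n$-small}]\le\delta\qquad\text{for all }n.
\end{equation}
Let $U$ be the local event that all sites of $\B(1)$ are regular and some open path from $\B(r-1)$ leaves $\B(R+1)$. On $U$ all sites of $\B(1)$ are in one class. Since the infinite cluster is unique, we can choose $R$ such that $\P[U]\ge1-2\delta$. By Pinsker's inequality there is $s_0>0$ such that
\begin{equation}\label{eq:U}
\nu[U]\ge1-3\delta\qquad\text{for all }\nu\in\M(s_0).
\end{equation}

We only consider $n\ge|\B(R)|$, not necessarily an integer. We record three deterministic facts.
\begin{itemize}\itemsep0pt
\item[(R1)] A regular site $x$ is $n$-small if and only if $|C_x|\le n$. So smallness is a property of classes.
\item[(R2)] An $n$-small class has at most $2n/\theta$ sites. Indeed, $\sum_x|C\cap\B(x,r)|=|C||\B(r)|$ for every cluster $C$.
\item[(R3)] If $\omega'\le\omega$, if $x\sim y$ in $\omega'$, and if $x,y$ are regular in $\omega$, then $x\sim y$ in $\omega$.
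\end{itemize}

Distinct clusters can share closed boundary sites, so the events that they are small need not occur disjointly. The following inequality shows that they can help each other only to a bounded extent.

\begin{theorem}\label{thm:holder}
Consider independent site percolation, with arbitrary probabilities, on a finite subset of $\Z^d$. Let $S_1,\dots,S_j$ be disjoint sets of sites, and let $\mathcal C_i$ be the union of the clusters meeting $S_i$. Let $f_i\ge0$ be a non-increasing function of a set of sites, which vanishes on every set that meets some $S_{i'}$ with $i'\ne i$. Then
\[
\E\Big[\prod_{i=1}^jf_i(\mathcal C_i)\Big]\le\prod_{i=1}^j\E\big[f_i(\mathcal C_i)^{4d}\big]^{1/(4d)}.
\]
\end{theorem}

The proof is given in Section~\ref{sec:holder}. Below, $\Gamma$ is a random subset of $\Lambda$ which contains each site independently with probability $\lambda$, where $0<\lambda\le\delta/|\B(2R)|$. Its points are called \emph{marks}.

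\begin{lemma}\label{l:classes}
Let $\omega'$ be a random configuration on $\Lambda$, coupled with $\Gamma$ in any way. The number $\mathcal N$ of classes of $\omega'$ which contain a mark satisfies
\[
\E\mathcal N\le\delta'\big(D(\omega'|\Gamma)+\lambda V\big)+o(V).
\]
\end{lemma}

\begin{proof}
Let $n=1/(\delta\lambda)$. Let $\Gamma_0$ consist of the marks at distance more than $2R$ from all other marks and more than $n+R$ from $\Lambda^c$. Then $\E|\Gamma\setminus\Gamma_0|\le\delta\lambda V+o(V)$. Let $N_1$ be the number of irregular sites in $\Gamma_0$. Call $S\subseteq\Gamma_0$ \emph{separated} if its sites are $n$-small and no cluster meets two of the boxes $\B(x,r)$, $x\in S$. Let $N_2$ be the largest size of a separated set. Regular $n$-small sites of $\Gamma_0$ from distinct classes form a separated set, and at most $V/n$ clusters have more than $n$ sites. Hence
\[
\mathcal N\le|\Gamma\setminus\Gamma_0|+\delta\lambda V+N_1+N_2 .
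\]

Fix $\Gamma$ and $T>0$. By Theorem~\ref{thm:holder}, the $\P^\psi$-expectation of $e^{TN_2}$ is at most
\[
\sum_{S\subseteq\Gamma_0}e^{T|S|}\,\P^\psi[S\text{ is separated}]\le\prod_{x\in\Gamma_0}\Big(1+e^T\,\P^\psi[x\text{ is $n$-small}]^{1/(4d)}\Big).
\]
By independence, that of $e^{TN_1}$ is at most $\prod_{x\in\Gamma_0}(1+e^T\P^\psi[x\text{ is irregular}])$. By \eqref{eq:delta}, the choice of $R$ and Jensen's inequality, the logarithm of each product has mean at most $2e^T\delta^{1/(4d)}|\Gamma|$.

Apply Lemma~\ref{l:lsi}(b) to $\nu=\law(\omega'|\Gamma)$, and use $\int g\,d\nu^\psi\le D(\nu^\psi\|\P^\psi)+\log\int e^g\,d\P^\psi$. We get
\[
T\,\E N_i\le2A\,D(\omega'|\Gamma)+2e^T\delta^{1/(4d)}\lambda V,\qquad i=1,2.
\]
It remains to take $T=\frac1{4d}\log\frac1\delta$.
\end{proof}

\begin{definition}
Let $\M(s,n)=\{\nu\in\M(s):\nu[0\text{ is $n$-small}]\ge1/2\}$, and
\[
\sigma(n)=\inf\{s:\M(s,n)\ne\emptyset\}.
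\]
\end{definition}

The infimum is attained, by compactness, and $\sigma$ is non-increasing.

\begin{lemma}\label{l:first}
If $\delta$ is small, then $\theta/(\delta'n)\le\sigma(n)\le Cn^{-1/d}$ for all large $n$.
\end{lemma}

\begin{proof}
Given $\psi$, close every site of $\Lambda$ which has a coordinate divisible by $\lfloor n^{1/d}\rfloor$, and sample the others from $\P^\psi$. Then all sites are $n$-small. Each closed site costs entropy $-\E\log\Phi(-\psi_0)$, which is finite by \eqref{eq:herbst}. Now \eqref{eq:limit} gives the upper bound.

For the lower bound, let $\omega'$ be the restriction to $\Lambda$ of a sample from a law in $\M(s,n)$. Take $\Gamma$ independent of $\omega'$, with $\lambda=\theta/(2n)$. By (R2), an $n$-small class has $j\le1/\lambda$ sites in $\Lambda$, so it contains a mark with probability at least $\lambda j/2$. Therefore $\E\mathcal N\ge\lambda V/4$. Lemma~\ref{l:classes} gives $\lambda/4\le\delta'(s+\lambda)$, and so $s\ge\lambda/(8\delta')$ if $\delta'\le1/8$.
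\end{proof}

\section{Superposition}\label{sec:super}

Let $\nu\in\M(s)$, $s\le s_0$. A \emph{labelling} of $\nu$ is a stationary pair $(\omega,c)$ in which $\omega$ has law $\nu$ and $c\in\{0,1\}^{\Z^d}$ is constant on each class of $\omega$. Let $\tilde\psi$ be a posterior environment for $\omega_\Lambda$, and let $\Gamma$ be independent of $(\omega,c,\tilde\psi)$. Put
\[
\mathcal H=H(c_\Gamma\,|\,\tilde\psi,\Gamma).
\]

We construct the \emph{$k$-fold superposition} of the labelling in two modes. In the \emph{quenched} mode we set $G=\tilde\psi$, and in the \emph{annealed} mode $G$ is a constant.
\begin{enumerate}\itemsep0pt
\item Sample $G$ and $\Gamma$. Given these, sample $a=(a^1,\dots,a^k)$, whose entries are independent with law $\law(c_\Gamma|G,\Gamma)$.
\item Let $\nu_0=\law(\omega_\Lambda|G)$ and $\nu_i=\law(\omega_\Lambda|G,\Gamma,c_\Gamma=a^i)$. Couple these laws by Lemma~\ref{l:min}, with reference measure $\P^{\tilde\psi}$ in the quenched mode and $\P$ in the annealed mode. This gives $\omega^0_\Lambda,\dots,\omega^k_\Lambda$ and their minimum $\omega'$.
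\item Extend each $\omega^i_\Lambda$ to a pair $(\omega^i,c^i)$ on $\Z^d$, using the conditional law of $(\omega,c)$ given $G$, $\Gamma$, $\omega_\Lambda=\omega^i_\Lambda$ and, if $i\ge1$, $c_\Gamma=a^i$.
\end{enumerate}
By construction, $\omega'\le\omega^i$, and $(G,\Gamma,\omega^i,c^i)$ has the same law as $(G,\Gamma,\omega,c)$ for every $i$. Moreover,
\begin{equation}\label{eq:indep}
\omega^0,\ c^1_\Gamma,\ \dots,\ c^k_\Gamma\quad\text{are independent given $(G,\Gamma)$.}
\end{equation}

\begin{lemma}\label{l:super}
In the annealed mode,
\begin{equation}\label{eq:ann}
D(\omega'|\Gamma)\le8A^2k\,(sV+\mathcal H).
\end{equation}
In the quenched mode, if $\delta$ is small in terms of $k,A,d$,
\begin{equation}\label{eq:que}
D(\omega'|\Gamma)\le4ksV+k\delta'\lambda V+o(V).
\end{equation}
\end{lemma}

\begin{proof}
Define $D_1,D_2$ by \eqref{eq:D12} for the law $\nu_\Lambda$, so that $D_1+D_2\le sV$. By \eqref{eq:chain},
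\begin{equation}\label{eq:pin}
\E D\big(\law(\omega_\Lambda|\tilde\psi,\Gamma,c_\Gamma)\|\P^{\tilde\psi}\big)=D_2+I(\omega_\Lambda;c_\Gamma|\tilde\psi,\Gamma)\le D_2+\mathcal H .
\end{equation}
Given $(\Gamma,c_\Gamma)$, the vector $\tilde\psi$ is still a posterior environment for $\omega_\Lambda$. So in the annealed mode Lemma~\ref{l:lsi}(a) gives $\E D(\nu_i\|\P)\le2A(D_2+\mathcal H)$ for $i\ge1$. Lemma~\ref{l:min} and convexity then give \eqref{eq:ann}.

In the quenched mode, Lemma~\ref{l:min} and \eqref{eq:pin} give
\[
\E D\big(\law(\omega'|\tilde\psi,\Gamma,a)\|\P^{\tilde\psi}\big)\le(k+1)D_2+k\mathcal H .
\]
We recover the term $k\mathcal H$ when we average over $a$. Indeed,
$I(\omega';a|\tilde\psi,\Gamma)\ge k\mathcal H-H(a|\omega',\Gamma)$. By data processing and \eqref{eq:chain},
\[
D(\omega'|\Gamma)\le D_1+\E D\big(\law(\omega'|\tilde\psi,\Gamma)\|\P^{\tilde\psi}\big)\le(k+1)sV+H(a|\omega',\Gamma).
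\]
To describe $a^i=c^i_\Gamma$, first give the set of marks which are irregular in $\omega^i$, together with their labels. By \eqref{eq:U} this has entropy at most $(\h(3\delta)+3\delta)\lambda V$ given $\Gamma$. By (R3), the labels of the other marks are constant on the classes of $\omega'$, so $\mathcal N$ more bits suffice. Lemma~\ref{l:classes} now gives
\[
H(a|\omega',\Gamma)\le k\delta'\big(D(\omega'|\Gamma)+\lambda V\big)+o(V).
\]
Since $D(\omega'|\Gamma)$ is finite, \eqref{eq:que} follows when $k\delta'\le1/2$.
\end{proof}

A bound on $D(\omega'|\Gamma)$ also makes the marks a fair sample of $\omega'$.

\begin{lemma}\label{l:fair}
Suppose that $D(\omega'|\Gamma)\le\eps^2\lambda V$, where $0<\eps\le1$. Then $D(\omega')\le\lambda V$, and every set $Z\subseteq\Lambda$ determined by $\omega'$ satisfies
\[
\E|Z|\ge\lambda^{-1}\E|Z\cap\Gamma|-2\eps V .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:chain}, $D(\omega'|\Gamma)=D(\omega')+I(\omega';\Gamma)$. If $\omega'$ and $\Gamma$ were independent, the variable $g=\eps(|Z\cap\Gamma|-\lambda|Z|)$ would satisfy $\log\E e^g\le\eps^2\lambda V$. Hence $\E g\le I(\omega';\Gamma)+\eps^2\lambda V\le2\eps^2\lambda V$.
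\end{proof}

\section{The cost of small clusters}\label{sec:cost}

The statements in this section involve parameters $\alpha,\eta,K,b$. We say that a statement holds \emph{eventually} if there is $\delta_0>0$, depending only on its parameters and on $A,d,\theta$, such that for each $\delta\le\delta_0$ it holds for all large $n$ and all small $s>0$. The thresholds for $n$ and $s$ may depend on $\delta$, the parameters and the environment. The density $\lambda$ will always be a fixed multiple of $s$.

\subsection{Increasing the density of small sites}

\begin{lemma}\label{l:amp}
For $\alpha\in(0,1/2]$ there is a constant $C(\alpha)$, depending only on $\alpha$ and $A$, such that eventually the following holds. If some $\nu\in\M(s)$ has $\nu[0\text{ is $n$-small}]\ge\alpha$, then $\sigma(n)\le C(\alpha)s$.
\end{lemma}

\begin{proof}
Suppose that $\beta=\nu[0\text{ is $n$-small}]\in[\alpha,1/2)$. Use the labelling $c_x=\1\{x\text{ is $n$-small}\}$ and $k=1$. Let $p_x$ be the probability that $c_x=1$ given $G$, and let $\gamma_G=V^{-1}\sum_{x\in\Lambda}\E[p_x(1-p_x)]$. A site which is $n$-small in $\omega^0$ or $\omega^1$ is $n$-small in $\omega'$. So, by \eqref{eq:indep}, the expected number of $n$-small marks of $\omega'$ is at least $(\beta+\gamma_G)\lambda V$. In the annealed mode $\gamma_G\ge\alpha/2$. Let $\gamma$ be the value of $\gamma_G$ in the quenched mode. Since $\h(p)\le2\sqrt{p(1-p)}$, we have $\mathcal H\le2\sqrt\gamma\,\lambda V$.

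Choose $\gamma_0\in(0,\alpha/2]$ with $32A^2\sqrt{\gamma_0}\le(\alpha/8)^2$. Let $\lambda=bs$, with $b$ large in terms of $\alpha$ and $A$. If $\gamma\le\gamma_0$, we use the annealed mode, where \eqref{eq:ann} gives $D(\omega'|\Gamma)\le(\alpha/8)^2\lambda V$. Otherwise we use the quenched mode, where \eqref{eq:que} gives $D(\omega'|\Gamma)\le(\gamma_0/4)^2\lambda V$ for small $\delta$ and large $N$.

In both cases, by Lemma~\ref{l:fair}, the expected number of $n$-small sites of $\omega'$ in $\Lambda$ is at least $(\beta+\gamma_0/2)V$. A local limit belongs to $\M(2Abs)$, and under it $0$ is $n$-small with probability at least $\beta+\gamma_0/2$. Repeat this step at most $\lceil1/\gamma_0\rceil$ times.
\end{proof}

\subsection{Cutting small clusters}

Let $\nu\in\M(s,n)$. From now on we use the following labelling: the $n$-small classes receive independent fair bits, and all other sites receive $0$. Define
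\begin{equation}\label{eq:rho}
\rho_\nu(y)=\mathrm{Prob}[c_0\ne c_y]=\tfrac12\,\nu[0\not\sim y,\text{ and $0$ or $y$ is $n$-small}].
\end{equation}
By stationarity $\rho_\nu$ is subadditive, and by \eqref{eq:U} it is at most $3\delta$ on $\B(1)$. In either mode, let $\rho_G(x,y)$ be the probability that $c_x\ne c_y$ given $G$. We call $x\in\Lambda$ \emph{$(\eta,m)$-loose} if
\[
|\{y\in\Lambda:\rho_G(x,y)\le\eta\}|\le m .
\]

\begin{lemma}\label{l:cut}
Let $\alpha,\eta\in(0,1/2]$ and $K,b\ge1$. Put $k=\lceil\eta^{-1}\log(2K/\theta)\rceil$, $m=n/K$ and $\lambda=bs$. Eventually the following holds. Let $\nu\in\M(s,n)$, and suppose that in one of the two modes, for infinitely many $N$,
\begin{itemize}\itemsep0pt
\item[(i)] the expected number of sites of $\Lambda$ which are $(\eta,m)$-loose and $n$-small is at least $\alpha V$;
\item[(ii)] the $k$-fold superposition satisfies $D(\omega'|\Gamma)\le(\alpha/16)^2\lambda V$.
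\end{itemize}
Then $\sigma(768m/\alpha^2)\le2A\,C(\alpha/32)\,\lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:first} we may assume that $\lambda m\ge1$. Call two marks $x,y$ \emph{twins} if $x\sim y$ in $\omega^0$ and $c^i_x=c^i_y$ for $i=1,\dots,k$. Condition on $G$, on $\omega^0$ and on $x\in\Gamma$, where $x$ is loose and is $n$-small in $\omega^0$. Recall that $\Gamma$ is independent of $(G,\omega^0)$. By \eqref{eq:indep} and (R2), the expected number of twins of $x$ is at most
\[
1+\lambda m+\lambda\,\frac{2n}\theta\,(1-\eta)^k\le3\lambda m .
\]
Let $W$ be the set of marks which have at most $6\lambda m$ twins and are regular in all of $\omega^0,\dots,\omega^k$. By Markov's inequality, (i) and \eqref{eq:U},
\[
\E|W|\ge\big(\alpha/2-3(k+1)\delta\big)\lambda V\ge3\alpha\lambda V/8 .
\]

By (R3), points of $W$ in one class of $\omega'$ are twins. So each class of $\omega'$ contains at most $6\lambda m$ points of $W$. The classes with more than $48m/\alpha$ sites in $\Lambda$ therefore contain at most $\alpha\lambda V/8$ points of $W$ in total. Let $Z$ be the set of sites of $\Lambda$ in the other classes. Then $\E|Z\cap\Gamma|\ge\alpha\lambda V/4$, and Lemma~\ref{l:fair} gives $\E|Z|\ge\alpha V/8$.

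Put $m'=768m/\alpha^2$. At most $V/m'$ clusters of $\omega'$ have more than $m'$ sites, and their classes contribute at most $\alpha V/16$ sites to $Z$. The other sites of $Z$ are irregular or $m'$-small. A local limit of $\omega'$ lies in $\M(2A\lambda)$, and under it $0$ is $m'$-small with probability at least $\alpha/16-3\delta\ge\alpha/32$. Lemma~\ref{l:amp} concludes the proof.
\end{proof}

We now combine the two modes. If many sites are loose given the environment, the quenched superposition cuts the clusters efficiently. If few are, then $\mathcal H$ is small and the annealed superposition is cheap.

\begin{proposition}\label{p:dich}
There is $C_1=C_1(A)$ with the following property. For $\eta\in(0,1/2]$ and $K\ge1$ there is $K^*\ge K$ such that, eventually, if some $\nu\in\M(s,n)$ satisfies
\begin{equation}\label{eq:thin}
|\{y\in\Z^d:\rho_\nu(y)\le\eta\}|\le n/K,
\end{equation}
then
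\begin{equation}\label{eq:alt}
\sigma(3072\,n/K)\le C_1\eta^{-1}\log(2K/\theta)\,s\qquad\text{or}\qquad\sigma(n/K^*)\le(K^*)^{1/(4d)}s .
\end{equation}
\end{proposition}

\begin{proof}
Let $k=\lceil\eta^{-1}\log(2K/\theta)\rceil$ and $b=2^{14}A^2k$. Choose $\eta'\in(0,1/2]$ with $\h(\eta')+3\eta'<1/b$, and put $\alpha=(\eta')^2$. Let $K'$ be a large number, fixed below, and let $m'=n/K'$. In this proof \emph{loose} means $(\eta',m')$-loose in the quenched mode, unless stated otherwise.

\medskip
\emph{Case 1: for infinitely many $N$, the expected number of loose $n$-small sites is at least $\alpha V$.}
Apply Lemma~\ref{l:cut} in the quenched mode, with the parameters $\alpha,\eta',K'$. The number of copies is $k'=\lceil\log(2K'/\theta)/\eta'\rceil$, and we take $\lambda=8k'(16/\alpha)^2s$. Condition (ii) follows from \eqref{eq:que} for small $\delta$. With $K^*=\alpha^2K'/768$ we get $\sigma(n/K^*)\le C'k's$, where $C'$ depends only on $\alpha$ and $A$. Since $k'$ is logarithmic in $K'$, we can fix $K'$ so that $K^*\ge K$ and $C'k'\le(K^*)^{1/(4d)}$. This is the second bound in \eqref{eq:alt}.

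\medskip
\emph{Case 2: that expectation is less than $\alpha V$ for all large $N$.}
Split $\Lambda$ according to whether the probability of being $n$-small given $\tilde\psi$ is at least $\eta'/2$. The first part contains on average at most $2\eta'V$ loose sites. Any two sites $x,y$ of the second part have $\rho_{\tilde\psi}(x,y)\le\eta'$, so this part contains at most $m'$ loose sites.

Take $\lambda=bs$. By Lemma~\ref{l:first} we may assume that $\lambda m'\ge1/\eta'$. To bound $\mathcal H$, reveal the labels of the marks in a uniformly random order. A mark $x$ which is not loose is preceded by a mark $y$ with $\rho_{\tilde\psi}(x,y)\le\eta'$, except with probability at most
\[
\int_0^1(1-\lambda u)^{\lfloor m'\rfloor}\,du\le\frac1{\lambda m'}\le\eta'.
\]
When there is such a $y$, the conditional entropy of $c_x$ is at most $\h(\eta')$. The chain rule gives, for large $N$,
\[
\mathcal H\le(\h(\eta')+3\eta')\lambda V+o(V)\le sV .
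\]
By \eqref{eq:ann}, the annealed $k$-fold superposition satisfies $D(\omega'|\Gamma)\le16A^2ksV=2^{-10}\lambda V$. By \eqref{eq:thin}, every site is $(\eta,n/K)$-loose in the annealed mode. Lemma~\ref{l:cut}, with $1/2$ in place of $\alpha$, gives the first bound in \eqref{eq:alt}.
\end{proof}

\subsection{Two consequences}

We use the following observation twice. Let $\kappa>0$ and $K_1,K_2>1$, and suppose that for every large $n$ we have $\sigma(n/K_i)\le K_i^\kappa\sigma(n)$ for some $i\in\{1,2\}$. Since $\sigma$ is positive and non-increasing, iteration gives $\sigma(n)\ge cn^{-\kappa}$. We apply Proposition~\ref{p:dich} with $s$ a fixed multiple of $\sigma(n)$, which is allowed because $\sigma(n)\to0$.

\begin{corollary}\label{c:growth}
If $\delta$ is small, then $\sigma(n)\ge cn^{-2/3}$ for all large $n$.
\end{corollary}

\begin{proof}
Let $\nu\in\M(\sigma(n),n)$. By \eqref{eq:rho}, if $\rho_\nu(y)\le1/8$, then
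\begin{equation}\label{eq:near}
\nu[0\text{ is $n$-small},\ 0\sim y]\ge1/4 .
\end{equation}
By (R2), there are at most $8n/\theta$ such $y$. Let $j$ be a large integer, $\eta=1/(16j)$ and $3\delta\le\eta$. The points $jy+z$ with $\rho_\nu(y)\le\eta$ and $z\in\{0,\dots,j-1\}^d$ are distinct, and $\rho_\nu(jy+z)\le j\eta+3j\delta\le1/8$. So \eqref{eq:thin} holds with $K=\theta j^d/8$. Since $d\ge2$, for large $j$ we have $K>3072$ and
\[
16jC_1\log(2K/\theta)\le(K/3072)^{2/3}.
\]
Thus \eqref{eq:alt} and the observation apply with $\kappa=2/3$.
\end{proof}

\begin{corollary}\label{c:thick}
Let $\eta=10^{-3}$. There is $K$ such that, if $\delta$ is small, there are arbitrarily large $n$ and probability measures $\mu$ on $\B(3n)$ with the following properties:
\begin{itemize}\itemsep0pt
\item[(a)] $\mu(y)\le K/n$ for all $y$;
\item[(b)] $\mu$ is within total variation distance $1/3$ of its translate by any unit vector;
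\item[(c)] $\sum_y\mu(y)\rho_\nu(y)\le2\eta$ for every $\nu\in\M(8A^2\sigma(n),n)$.
\end{itemize}
\end{corollary}

\begin{proof}
Choose $K>3072$ so large that
\[
8A^2C_1\eta^{-1}\log(2K/\theta)\le(K/3072)^{1/(2d)}\qquad\text{and}\qquad8A^2\le K^{1/(4d)}.
\]
Suppose that for every large $n$ some $\nu\in\M(8A^2\sigma(n),n)$ satisfies \eqref{eq:thin}. Then \eqref{eq:alt} and the observation give $\sigma(n)\ge cn^{-1/(2d)}$, contrary to Lemma~\ref{l:first}.

So there are arbitrarily large $n$ for which every such $\nu$ has $\rho_\nu\le\eta$ at more than $n/K$ points. These points lie in $\B(2n)$, by \eqref{eq:near}. In other words, for each $\nu$ there is a probability measure $\mu_0\le K/n$ on $\B(2n)$ with $\sum_y\mu_0(y)\rho_\nu(y)\le\eta$. This sum is continuous and affine in each of $\mu_0$ and $\nu$, which range over convex compact sets. By the minimax theorem, one $\mu_0$ works for all $\nu$. Let $\mu$ be its convolution with the uniform measure on $\B(1)$. Then (a) and (b) are clear, and (c) holds when $3\delta\le\eta$.
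\end{proof}

\section{A dominant cluster}\label{sec:giant}

We fix a small $\delta$ for which both corollaries hold, and let $\eta,K,n,\mu$ be as in Corollary~\ref{c:thick}. For $z\in\Z^d$, let $F_z$ be the increasing event that there is a connected set of open sites $\mathcal K\subseteq\B(z,5n)$ with
\begin{equation}\label{eq:Fz}
\mu\big(\{y:\B(z+y,r)\cap\mathcal K\ne\emptyset\}\big)\ge0.9 .
\end{equation}

\begin{lemma}\label{l:giant}
If $n$ is large, then $\P[F_0^c]\le\exp(-cn^{1/3})$.
\end{lemma}

\begin{proof}
Let $g=-\log\P[F_0^c]$ and $\beta=K/(\eta^2n)$. By Corollary~\ref{c:growth} it is enough to show that $\beta g>\sigma(n)$. Suppose that $\beta g\le\sigma(n)$.

Let $Z\subseteq\Z^d$ contain each site independently with probability $\beta$. Given $Z$, use Lemma~\ref{l:min} to couple on $\Lambda$ a law from $\M(\sigma(n),n)$ and all the laws $\P[\,\cdot\,|F_z^c]$ with $z\in Z$ and $\B(z,5n)\subseteq\Lambda$. The minimum $\omega'$ satisfies $D(\omega')\le2A(\sigma(n)+\beta g)V$. Take a joint local limit of $(\omega',Z)$. We obtain a stationary pair $(\omega,Z)$ such that $Z$ has its original law, $\omega$ has a law $\nu\in\M(8A^2\sigma(n),n)$, and $F_z$ fails for every $z\in Z$. Label the $n$-small classes by fair bits as before.

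Let $Y,Y'$ have law $\mu$ and be independent of each other and of everything else. Let $Q$ be the joint law of all these variables conditioned on $0\in Z$. The weight $W=\beta^{-1}\sum_y\mu(y)\1\{-y\in Z\}$ has mean $1$ and variance at most $K/(\beta n)=\eta^2$. By stationarity and Corollary~\ref{c:thick}(c),
\[
Q[c_Y\ne c_{Y+Y'}]=\E\big[W\,\1\{c_0\ne c_{Y'}\}\big]\le3\eta .
\]
In the same way, $Q[Y\text{ is $n$-small}]\ge1/2-\eta$. Exchanging $Y$ and $Y'$ gives $Q[c_{Y'}\ne c_{Y+Y'}]\le3\eta$. Hence $Q[c_Y\ne c_{Y'}]\le6\eta$, and so
\begin{equation}\label{eq:contra}
Q[Y\text{ is $n$-small},\ Y\not\sim Y']\le12\eta .
\end{equation}

On the other hand, $F_0$ fails $Q$-almost surely. If $y\in\B(3n)$ is regular and $n$-small, then $C_y\subseteq\B(5n)$, so the class of $y$ has $\mu$-mass less than $0.9$. This is also true if $y$ is irregular, since then its class is $\{y\}$. So the left side of \eqref{eq:contra} is at least $(1/2-\eta)/10>12\eta$, a contradiction.
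\end{proof}

\begin{proposition}[Finite-size criterion]\label{p:crit}
Assume $\theta>0$ and let $\eps>0$. There are an integer $L$, an event $E_0$, and a rule which on $E_0$ selects an open site $v_0\in\B(L)$, the last two depending only on the configuration in $\B(L)$, whose translates $E_z,v_z$ satisfy:
\begin{itemize}\itemsep0pt
\item[(a)] if $z,z'$ are neighbors, then on $E_z\cap E_{z'}$ an open path in $\B(z,L)$ joins $v_z$ to $v_{z'}$;
\item[(b)] $\P[E_z\text{ for all }z\in\B(L)]>1-\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $F_z'$ be the event that $\mu(\{y:z+y\text{ is irregular}\})\le0.1$. Under $\P$ a site is irregular with probability at most $2\delta\le0.05$. Let $\nu$ be $\P$ conditioned on the failure of $F_0'$. Pinsker's inequality, Jensen's inequality and Lemma~\ref{l:shearer} give
\[
2\,(0.05)^2\le\sum_y\mu(y)D\big(\nu_{\B(y,R)}\|\P\big)\le\frac Kn\,2A|\B(R)|\,\log\frac1{1-\P[F_0']}.
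\]
Thus $F_0'$ fails with probability at most $e^{-cn}$. Put $L=\lceil6n\rceil$ and $E_z=F_z\cap F_z'$. By Lemma~\ref{l:giant}, (b) holds if $n$ is large.

On $E_z$ choose, by a fixed rule, a set $\mathcal K_z$ as in \eqref{eq:Fz} and a site $v_z\in\mathcal K_z$. Since $\mathcal K_z$ meets at least $0.9n/K$ boxes of radius $r$, it has more than $|\B(R)|$ sites when $n$ is large. So if $x$ is regular and $\mathcal K_z$ meets $\B(x,r)$, then $\mathcal K_z$ meets the crossing component of $x$. The set $T_z$ of such $x$ satisfies $\mu(T_z-z)\ge0.8$. For a neighbor $z'$, Corollary~\ref{c:thick}(b) gives $\mu(T_{z'}-z)\ge0.8-1/3$. Hence $T_z\cap T_{z'}\ne\emptyset$, and the crossing component of a common point joins $\mathcal K_z$ to $\mathcal K_{z'}$. This proves (a).
\end{proof}

\section{Proofs of Theorems~\ref{thm:cont}, \ref{thm:chem} and \ref{thm:shape}}\label{sec:proofs}

\subsection{Good and bad blocks}

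Fix a law in $\mathcal E_A$ with $\theta>0$, and apply Proposition~\ref{p:crit} with a small $\eps$. To each $a\in\Z^d$, called a \emph{block}, we associate the box $Q_a=\B(La,2L)$. Every site lies in at most $5^d$ of these boxes. For $\kappa>0$ and $M<\infty$ put
\[
\omega^-_x=\1\{\xi_x+\psi_x\ge\kappa\},\qquad\chi_a=\min\big\{1,\ (M^{-1}\max\nolimits_{Q_a}|\psi|-1)_+\big\}.
\]
We call $a$ \emph{good} if $E_z$ occurs in $\omega^-$ for all $z\in\B(La,L)$ and $\chi_a<1$. Otherwise $a$ is \emph{bad}. The sites $v_z$ will be those selected in $\omega^-$. If $a,a'$ are neighboring good blocks, then an open path in $Q_a$ joins $v_{La}$ to $v_{La'}$.

For small $\kappa$ and large $M$, the first requirement fails with probability less than $\eps$, and $\E\chi_0<1/2$. Both inequalities concern expectations of bounded continuous local functions of $\psi$. They therefore hold on a neighborhood of the given law in $\mathcal E_A$. All bounds below are uniform on this neighborhood.

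Let $T$ be a finite set of blocks. Lemma~\ref{l:shearer}, applied to the environment $\psi-\kappa$, shows that the first requirement fails throughout $T$ with probability at most $\eps^{|T|/(2A5^d)}$. The function $\sum_{a\in T}\chi_a$ has Lipschitz constant at most $\sqrt{5^d|T|}/M$. So, by \eqref{eq:herbst}, the second fails throughout $T$ with probability at most $\exp(-M^2|T|/(8A5^d))$. If all blocks of $T$ are bad, one of the requirements fails on at least half of $T$. Hence, for any prescribed $\eps_1=\eps_1(d)>0$, we can choose $\eps$ and $M$ so that
\begin{equation}\label{eq:peierls}
\P[\text{all blocks of $T$ are bad}]\le\eps_1^{|T|}\qquad\text{for all finite }T.
\end{equation}

We now use the standard geometry of static renormalization, as in \cite{AP}. A \emph{bad component} is a $*$-connected component of bad blocks. For small $\eps_1$ all bad components are almost surely finite. The \emph{hull} of a bad component is its union with the finite nearest neighbor components of its complement. Its \emph{boundary} is the set of blocks outside the hull which are $*$-adjacent to the component. The boundary consists of good blocks and is nearest neighbor connected \cite{Tim}. Call a block \emph{free} if it lies in no hull.
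\begin{itemize}\itemsep0pt
\item[(G1)] Let $\gamma$ be a nearest neighbor path between two free blocks. These blocks are joined by a path of good blocks which lies in the union of $\gamma$ and the boundaries of the bad components meeting $\gamma$. Indeed, follow $\gamma$ and go around each hull along its boundary.
\item[(G2)] If a nearest neighbor connected set of blocks has diameter more than $\ell$, and all hulls meeting it have diameter at most $\ell$, then it contains a free block. Indeed, the block at which it leaves a maximal hull is free.
\end{itemize}
By Poincar\'e recurrence, almost surely there are infinitely many free blocks if there is one. So, by (G1), $v_{La}\in\set_\infty$ for every free $a$.

\subsection{Proof of Theorem~\ref{thm:chem}}

We may assume that $t$ is large. Let $\ell=\lfloor t^{1/(4d)}\rfloor$. For each pair of blocks in $\B(2t)$ fix a shortest lattice path between them. By \eqref{eq:peierls} and the exponential bound on the number of $*$-connected sets, the following event has probability at least $1-Ct^{2d}e^{-\ell}$:
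\begin{equation}\label{eq:event}
\begin{array}{c}
\text{all hulls meeting $\B(2t)$ have diameter at most $\ell$, and the bad components}\\
\text{meeting any one of the fixed paths have total size at most $Ct$.}
\end{array}
\end{equation}
Assume that \eqref{eq:event} holds. By (G2) there is a free block in $\B(\ell)$, which gives part (a).

Condition on $(\psi,\omega^-)$, which determines the good blocks. The states of the sites in $\omega$ are then independent. If $a$ is good, then $|\psi|\le2M$ on $Q_a$. So all of $Q_a$ is open in $\omega$ with probability at least some $p_0=p_0(\kappa,M,L)>0$.

Fix $x\in\B(t)$ and consider the annuli $\B(x,j\ell^2)\setminus\B(x,(j-1)\ell^2)$, $j=1,\dots,\ell$. By (G2), applied to its middle third, any path across an annulus meets a box $Q_a$ which lies in that annulus and has $a$ free. Call such boxes \emph{targets}. Explore the cluster of $x$ in $\B(x,\ell^3)$ site by site. In each annulus, at the first time that the next site to be examined belongs to a target, reveal this whole target. None of its sites has been revealed earlier. With conditional probability at least $p_0$ it is fully open, and then $x$ is joined to $v_{La}$.

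If the cluster of $x$ leaves $\B(x,\ell^3)$, then all $\ell$ trials take place. So, except with probability $|\B(t)|(1-p_0)^\ell$, every $x\in\B(t)$ whose cluster leaves $\B(x,\ell^3)$ is joined inside that box to $v_{La}$ for some free $a$. The joining path has length at most $|\B(\ell^3)|\le Ct$. This applies to all $x$ in part (b), because $\sqrt t>2\ell^3$.

Given two such sites, join their free blocks using (G1) and the fixed path. By \eqref{eq:event}, the resulting path has at most $Ct$ blocks and stays within distance $\ell+1$ of the fixed path. It yields an open path of length at most $Ct$ in $\B(t+\ell^3+(\ell+3)L)\subseteq\B(2t)$. This proves (b). \qed

\subsection{Proof of Theorem~\ref{thm:cont}}

Let $\theta_t$ be the probability that the cluster of $0$ leaves $\B(t)$. This is a continuous function on $\mathcal E_A$, and $\theta_t\downarrow\theta$. So $\theta$ is upper semicontinuous, and hence continuous wherever it vanishes. Near a law with $\theta>0$, Theorem~\ref{thm:chem} gives
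\[
0\le\theta_t-\theta\le C\exp(-ct^{1/(4d)})
\]
uniformly, so $\theta$ is continuous there as well.

Finally, apply Lemma~\ref{l:shearer} to single sites. A finite set $T$ is fully open with probability at most $\P[\omega_0=1]^{|T|/(2A)}$, and the analogous bound holds for closed sites. Peierls' argument shows that $h_*$ is finite. By continuity, $\theta(\psi-h_*)=0$. \qed

\subsection{Proof of Theorem~\ref{thm:shape}}

The argument of \cite[Section~8]{DRS} deduces the shape theorem from three inputs:
\begin{itemize}\itemsep0pt
\item the law is invariant and ergodic under translations;
\item $\set_\infty$ meets $\B(t)$ with probability at least $1-C\exp(-c(\log t)^{1+\Delta})$, for some $\Delta>0$;
\item with the same probability, chemical distances between sites of $\set_\infty\cap\B(t)$ are at most $Ct$.
\end{itemize}
The first was checked in Section~\ref{sec:entropy}, and the other two follow from Theorem~\ref{thm:chem}. \qed

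\section{Proof of Theorem~\ref{thm:holder}}\label{sec:holder}

We reveal one site at a time, and change the weights of the clusters which touch the revealed site. This device is borrowed from the proof of the separation inequality of Wu and Yang \cite[Section~3]{WY}. Put $p=4d$.

Consider models in which each site is either \emph{fixed open} or carries finitely many independent coins, possibly none, and is open if one of its coins succeeds. Each coin has a success probability $\eps\le1/2$. We prove the inequality with the extra factor $\prod_{\text{coins}}(1+4\eps^2)$ on the right, by induction on the number of coins. This is enough. Indeed, a site with probability $\pi<1$ can be given $m$ coins with $\eps=1-(1-\pi)^{1/m}$, and the extra factor tends to $1$ as $m\to\infty$.

Look for an index $i$ and a site $u$ with a coin, such that $u$ is in $S_i$ or is adjacent to a site joined to $S_i$ by fixed open sites. If there is none, all the $\mathcal C_i$ are deterministic and the claim is trivial. Otherwise assume that $i=1$, and choose a coin at $u$, with success probability $\eps=1-q$. Superscripts $-$ and $+$ refer to the failure and the success of this coin, with the other coins unchanged. We write $f_i^\pm=f_i(\mathcal C_i^\pm)$. Note that $f_1^+\le f_1^-$.

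For $i\ge2$, let $T_i$ be the indicator that $u$ belongs to $S_i$ or is within graph distance $1$ of $\mathcal C_i^-$. It is an increasing function of $\mathcal C_i^-$. If $T_i=0$, then $\mathcal C_i^+=\mathcal C_i^-$. If $T_i=1$, then $\mathcal C_i^+$ meets $S_1$. Thus $f_i^+=(1-T_i)f_i^-$.

Let $J=\sum_{i\ge2}T_i$. We claim that $J\le2d$ whenever $\prod_if_i^-\ne0$. In that case the sets $\mathcal C_i^-$ are disjoint. If another coin makes $u$ open, then $J=0$. If not, then the index $1$ and each index with $T_i=1$ has $u\in S_i$ or has a neighbor of $u$ in $\mathcal C_i^-$. So there are at most $2d+1$ such indices, as claimed.

With the convention $0^0=1$, define
\[
X=\|f_1^-\|_p,\qquad Y=\|f_1^+\|_p,\qquad\Pi(z)=\prod_{i\ge2}\E\big[(f_i^-)^pz^{T_i}\big]^{1/p},\quad0\le z\le1 .
\]
The right side of the inequality to be proved is $(qX^p+\eps Y^p)^{1/p}\,\Pi(q)$. The left side is
\[
\E\Big[\big(qf_1^-+\eps f_1^+\1\{J=0\}\big)\prod_{i\ge2}f_i^-\Big].
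\]
For $z\in[q,1]$ and $J\le p/2$ we have
\[
qf_1^-+\eps f_1^+\1\{J=0\}\le qz^{-1/2}f_1^-z^{J/p}+(1-qz^{-1/2})f_1^+\1\{J=0\}.
\]
For $J=0$ this holds because $f_1^+\le f_1^-$, and for $J\ge1$ because $z^{J/p-1/2}\ge1$. Apply the induction hypothesis in the $-$ model to $f_1$ and the non-increasing functions $f_iz^{T_i/p}$, $i\ge2$, and in the $+$ model to the $f_i$. Up to the extra factor of the remaining coins, the left side is at most
\[
\Theta(z)=qz^{-1/2}X\,\Pi(z)+(1-qz^{-1/2})\,Y\,\Pi(0).
\]

The left side vanishes if $X\Pi(q)=0$, so we may normalize $X=\Pi(q)=1$. Write $\Pi(0)=e^{-b}$ with $b\in[0,\infty]$, and $a=(1-Y^p)/p\in[0,1/p]$. Since $p\ge4$, we have $p^{l-1}\ge2^l$ for $l\ge2$. Therefore
\[
\log Y-a=-2a-\sum_{l\ge2}\frac{p^{l-1}a^l}l\le\log(1-2a),\qquad\text{that is,}\qquad Ye^{-a}\le1-2a .
\]
If $b\ge a$, we take $z=q$ and get
\[
\Theta(q)=1-(1-\sqrt q\,)(1-Ye^{-b})\le1-\eps a .
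\]
If $b<a$, we take $z=1$. The function $\log\Pi$ is concave, so $\Pi(1)\le e^{b\eps/q}$. Also $b+Ye^{-b}$ is non-decreasing in $b$, so it is at most $a+Ye^{-a}\le1-a$. Hence
\[
\Theta(1)\le qe^{b\eps/q}+\eps Ye^{-b}\le1-\eps+\eps(b+Ye^{-b})+\eps^2\le1-\eps a+\eps^2 .
\]
The right side of the inequality equals $(1-\eps pa)^{1/p}$, which is at least $1-\eps a-\eps^2\ge1/2$. So in both cases $\Theta(z)$ is at most $1+4\eps^2$ times the right side. This completes the induction. \qed

\end{document}
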